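# Finite-time blow-up for the abcd Boussinesq systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the Boussinesq systems for surface water waves that blow up in finite time. In every sufficiently wide two-dimensional channel, blow-up occurs for the classical Boussinesq system and for every linearly well-posed $abcd$ system with $b,d>0$, including the BBM–BBM and Bona–Smith systems. The data are irrotational, have positive depth, and are localized perturbations of the rest state or of an arbitrary bore. On the line, we prove blow-up for an open set of BBM-type systems. In each case a solitary wave accelerates itself and reaches infinity in finite time.

## 1. Introduction

The $abcd$ systems of Bona, Chen and Saut [5] are

$$
\begin{aligned}
(1-b\Delta)\eta_t+\operatorname{div}(u+\eta u+a\Delta u)&=0,\\
(1-d\Delta)u_t+\nabla\big(\eta+\tfrac12|u|^2+c\Delta\eta\big)&=0.
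\end{aligned}\tag{1.1}
$$

The depth is $1+\eta$. The velocity is irrotational, so $\frac12\nabla|u|^2=u\cdot\nabla u$. We have scaled out the usual small parameter $\varepsilon$.

### Previous results

Existence on the time scale $1/\varepsilon$ was proved by Ming, Saut and Zhang [12], Saut and Xu [14], Saut, Wang and Xu [15], and Burtea [6]. Burtea [7] extended it to bores for the BBM-type systems $a=c=0$, and noted that a global theory was out of reach.

Large solutions of positive depth are global for the classical system $a=b=c=0$ in one dimension, by Schonbek [16] and Amick [1]. Small solutions are global for certain Hamiltonian systems, by [5] in one dimension and by Kwak and Muñoz [10] in two.

In the opposite direction, Bona and Chen [4] found numerical evidence of blow-up in one dimension. Bae and Granero-Belinchón [2] proved a conditional blow-up result for $b=d=0$, under sign assumptions on the whole evolution. Klein and Saut [9] state as an open question whether the two-dimensional classical system can blow up from data of positive depth. I know of no earlier proof of blow-up in that case, or for any system with $b,d>0$.

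### New results

Let $\Omega=\mathbb R\times(\mathbb R/L\mathbb Z)$, with coordinates $(x,y)$. In all Sobolev spaces on $\Omega$, scalar unknowns are even in $y$. Vector fields are curl-free, with first component even and second component odd. Solutions in this class describe a channel $0<y<L/2$ with impermeable walls.

A *background* is a bounded pair $(\eta_B,u_B)$ depending only on $x$, with $u_B$ parallel to the $x$-axis, $(\eta_B',u_B')\in H^\infty(\mathbb R)$, and $\inf(1+\eta_B)>0$. The rest state and smooth bores such as $\eta_B=\frac12\tanh x$ are examples.

**Theorem 1.** *There is an absolute constant $L_0$ with the following property. Assume one of:*

* *(I) $b,d>0$, and either $a,c\le0$ or $a=c>0$;*
* *(II) $a=b=c=0$ and $d>0$.*

*Let $L\ge L_0\sqrt d$. There are $\kappa>0$ and a nonzero field $W\in H^\infty(\Omega)$, depending only on $L$ and $d$, such that for every background and every sufficiently small $T>0$, system (1.1) has a solution satisfying*

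$$(\eta-\eta_B,u-u_B)\in C([0,T);H^\infty(\Omega)),\qquad \eta(0)\ge\eta_B,$$

$$(T-t)\,(u-u_B)\Big(t,\;x+\kappa\log\tfrac{T}{T-t},\;y\Big)\longrightarrow W\quad\text{in }H^1(\Omega)\text{ as }t\uparrow T.$$

*In particular, the initial depth is bounded below by a positive constant, and $\liminf_{t\uparrow T}(T-t)\|u(t)\|_{L^\infty}>0$. In case (II), $\eta(0)=\eta_B$ and the depth is positive for all $t<T$.*

In the scaling of [7] the width condition reads $L\ge L_0\sqrt{\varepsilon d}$. Every fixed channel is therefore covered once $\varepsilon$ is small. Case (II) shows that the Amick–Schonbek theorem fails in a two-dimensional channel.

**Theorem 2.** *There is $\delta_0>0$ with the following property. Let $a=c=0$ and $0<d<b<(1+\delta_0)d$. For every background and every sufficiently small $T>0$, system (1.1) on $\mathbb R$ has a solution with $(\eta-\eta_B,u-u_B)\in C([0,T);H^\infty(\mathbb R))$ and*

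$$\|u(t)\|_{L^\infty}\simeq(T-t)^{-1},\qquad \|\eta(t)\|_{L^\infty}\simeq(T-t)^{-2}.$$

The data in both theorems are large, so there is no conflict with long time existence. Theorem 2 does not assert positive initial depth. We do not settle the one-dimensional case $b=d$. On the whole plane, Theorem 1 gives blow-up for bounded smooth data, but not for data decaying in both directions.

### The mechanism

For large velocities, the second equation is dominated by

$$(1-d\Delta)u_t+\tfrac12\nabla|u|^2=0.\tag{1.2}$$

In one dimension, (1.2) conserves an $H^1$ norm and has solitary waves whose speed is proportional to their amplitude. In a channel, a corrugated wave bifurcates from the plane one. It leaves behind a wake of transverse velocity, and the pressure of this wake accelerates it. Section 2 turns this into an exact self-similar solution of (1.2). Sections 3–5 attach solutions of (1.1) to it. Section 6 proves Theorem 2.

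We borrow exponential weights from Pego and Weinstein [13], truncation from centre manifold theory, the entropy from Schonbek [16], and finite-dimensional shooting from works such as [11].

**Notation.** Rescaling space and time, we take $d=1$. Put $\Lambda=1-\Delta$ and $\Lambda_b=1-b\Delta$. Given $T$ and $\kappa$, set

$$\tau=T-t=Te^{-s},\qquad \Theta_sf(x,y)=f(x-\kappa s,y).$$

Auxiliary letters may be reused in different sections.

## 2. The self-similar profile

**Proposition 3.** *Let $k_0=\sqrt5/2$. For every $k<k_0$ sufficiently close to $k_0$, there are $\lambda>0$ and a nonconstant function $\Psi$, even and $2\pi/k$-periodic in $y$, such that*

$$\Lambda(\lambda-\partial_x)\Psi=\tfrac12|\nabla\Psi|^2,\qquad \nabla\Psi\in H^\infty,\qquad |\nabla\Psi|\le Ce^{-\lambda|x|/2}.\tag{2.1}$$

The periods $2\pi/k$ fill an interval, so their integer multiples cover a half-line $[L_0,\infty)$. For $L\ge L_0$ we thus obtain $\kappa=1/\lambda$ and $W=-\kappa\nabla\Psi$ on $\Omega$, with

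$$\kappa W_x-W-\tfrac12\nabla\Lambda^{-1}|W|^2=0.\tag{2.2}$$

Equivalently, $u_*=\tau^{-1}\Theta_sW$ solves (1.2).

### 2.1. Reformulation

Let

$$\vartheta=\operatorname{sech}(x/2),\qquad Q=3\vartheta^2,\qquad \varphi=\vartheta^3,\qquad \mathcal L=1-\partial_x^2-Q.$$

Then $Q-Q''=Q^2/2$ and

$$\mathcal L\vartheta^n=\Big(1-\frac{n^2}4\Big)\vartheta^n+\Big(\frac{n(n+1)}4-3\Big)\vartheta^{n+2}.\tag{2.3}$$

We have $\mathcal L\varphi=-\frac54\varphi$ and $\mathcal LQ'=0$. By Sturm's theorem these are the only nonpositive eigenvalues.

Rescale $y$ to have period $2\pi$. Thus $D=k\partial_y$, $\nabla=(\partial_x,D)$ and $\Lambda=1-\partial_x^2-D^2$. For $\lambda\ge0$ define

$$J_\lambda g(x,y)=\int_x^\infty e^{\lambda(x-z)}g(z,y)\,dz,\qquad S=J_0Q,\qquad\Phi=J_0\varphi,$$

so that $(\lambda-\partial_x)J_\lambda g=g$. We seek $\Psi=J_\lambda(Q+f)$. Its gradient is $(-Q-q,v)$, where

$$q=f-\lambda J_\lambda(Q+f),\qquad v=J_\lambda Df.\tag{2.4}$$

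The equation in (2.1) becomes $\Lambda f=Qq+\frac12q^2+\frac12v^2$.

Let $Y$ be the space of continuous functions with norm $\sup e^{x/2}|g|$, and let $\|g\|_{Y^1}=\|g\|_Y+\|\nabla g\|_Y$. On $Y$ we have $\|J_\lambda\|\le2$ and $\|J_\lambda-J_0\|\le4\lambda$.

The kernels of $\Lambda^{-1}$ and $\nabla\Lambda^{-1}$ are periodized Bessel kernels. They lie in $L^1(e^{3|x|/4}dx\,dy)$ and are Lipschitz in $k$ in that norm.

On functions even in $y$, the $L^2$ kernel of $\Lambda-Q$ at $k=k_0$ is spanned by $Q'$ and $\varphi\cos y$. These are eigenfunctions for every $k$. Let $\Pi$ be the orthogonal projection that removes them. It is bounded on $Y$ and commutes with $\Lambda-Q$.

The operator $K_k=\Lambda^{-1}(Q-I+\Pi)$ is compact on the even part of $Y$. A solution of $g=K_{k_0}g$ decays exponentially at both ends. It is then an $L^2$ null vector of $\Lambda-Q+I-\Pi$, and so vanishes. By the Fredholm alternative,

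$$\mathcal R_k=(I-K_k)^{-1}\Lambda^{-1}\Pi:Y\to Y^1$$

is bounded on even functions and Lipschitz in $k$ near $k_0$. It satisfies $(\Lambda-Q)\mathcal R_k=\Pi$.

### 2.2. A truncated problem

Let $A>0$ be small, and write

$$\lambda=\mu A^2,\qquad k^2=\tfrac54-\alpha A^2,\qquad \omega(x)=\operatorname{sech}(\lambda x/2),$$

with $(\mu,\alpha)$ in a compact subset of $(0,\infty)^2$.

Fix an even $n\in C_c^\infty(\mathbb R)$ with $n(\xi)=\xi^2/2$ for $|\xi|\le1$. Set

$$N(x,\xi)=A^{3/2}\omega^2\,n\big(\xi/(A^{3/4}\omega)\big).$$

Then $N=\xi^2/2$ for $|\xi|\le A^{3/4}\omega$, and

$$|N|\le C\min(\xi^2,A^{3/2}\omega),\qquad |\partial_\xi N|\le CA^{3/4}.\tag{2.5}$$

We first solve

$$\Lambda f=Qq+N(x,q)+N(x,v).\tag{2.6}$$

Write $f=A\varphi\cos y+r$ and

$$\mathcal G(r)=-\lambda QJ_\lambda(Q+f)+N(x,q)+N(x,v).$$

The map $\mathcal G:Y^1\to Y$ preserves evenness, has global Lipschitz constant $O(A^{3/4})$, and satisfies $\|\mathcal G(0)\|_Y\le CA^2$. Hence $r=\mathcal R_k\mathcal G(r)$ has a unique even solution. It is continuous in the parameters, and $\|r\|_{Y^1}\le CA^2$.

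With this $r$, equation (2.6) holds provided that

$$\langle\mathcal G,Q'\rangle=0,\qquad \langle\mathcal G,\varphi\cos y\rangle=-\alpha A^3\pi\int\varphi^2\,dx.\tag{2.7}$$

To expand $\mathcal G$, note that

$$|\xi(x,y)|\le CA(1+|x|)\min(1,e^{-x/2})\ \Longrightarrow\ N(x,\xi)=\tfrac12\xi^2+O_Y(A^4).\tag{2.8}$$

Indeed, the truncation is inactive for $x\ge-A^{-1/8}$, and elsewhere the weight $e^{x/2}$ makes the error smaller than any power of $A$.

We have $q=Aq_1+O_Y(A^2)$ and $v=Av_1+O_Y(A^2)$, with $q_1=\varphi\cos y$ and $v_1=-k_0\Phi\sin y$. By (2.5) and (2.8),

$$\mathcal G=A^2(g_0+g_2\cos2y)+O_Y(A^{11/4}),$$

$$g_0=-\mu QS+\tfrac14\big(\varphi^2+\tfrac54\Phi^2\big),\qquad g_2=\tfrac14\big(\varphi^2-\tfrac54\Phi^2\big).$$

Therefore $r=A^2(r_0+r_2\cos2y)+O_{Y^1}(A^{11/4})$, where

$$\mathcal Lr_0=\Pi g_0,\qquad(\mathcal L+5)r_2=g_2.$$

The functions $r_j$ lie in $Y$. They are also bounded, because $Qr_j$ and $g_j$ are bounded.

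The coefficients of $A^2$ in $q$ and $v$ are consequently

$$q_2=r_0-\mu S+r_2\cos2y,\qquad v_2=-2k_0(J_0r_2)\sin2y,$$

with remainders $O_Y(A^{11/4})$. A second use of (2.5) and (2.8) gives

$$\mathcal G=A^2(g_0+g_2\cos2y)+A^3(-\mu Q\Phi\cos y+q_1q_2+v_1v_2)+O_Y(A^{7/2}).\tag{2.9}$$

### 2.3. The two scalar equations

For $n=2,\dots,6$, the integrals $\int\vartheta^n dx$ equal $4,\ \pi,\ \frac83,\ \frac{3\pi}4,\ \frac{32}{15}$. The functions $S-6$ and $\Phi-\pi/2$ are odd. Hence

$$\int Q\varphi\Phi=\frac{9\pi^2}8,\qquad\int\varphi^2S=\frac{64}5,$$

$$\int g_0Q'=-\frac\mu2\int Q^3+\frac58\int Q\varphi\Phi=-\frac{144}5\mu+\frac{45\pi^2}{64}.$$

By (2.9), the conditions (2.7) take the form

$$\mu=\mu_*+O(A^{1/2}),\qquad \alpha\int\varphi^2=-B(\mu)+O(A^{1/2}),\tag{2.10}$$

where $\mu_*=25\pi^2/1024$ and $B$ is the affine function

$$B(\mu)=-\mu\Big(\frac{9\pi^2}8+\frac{64}5\Big)+\int\varphi^2r_0+\frac12\int r_2\Big(\varphi^2+\frac54(\pi^2-\Phi^2)\Big).$$

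Here we used $\int\varphi\Phi J_0r_2=\frac12\int r_2(\pi^2-\Phi^2)$.

We claim that $B(\mu_*)<0$. By (2.3), the even negative function $\psi=\frac12\vartheta^4-\vartheta^2$ solves $\mathcal L\psi=\varphi^2$. Also $\int\psi=-\frac83$ and $\int\psi Q=-\frac{24}5$. The even part of $\Phi^2$ is at least $\pi^2/4$, so

$$\int\varphi^2r_0=\int\psi g_0\le\frac{144}5\mu-\frac{5\pi^2}{24}.$$

Next, $-\varphi'\le\frac32\varphi$ gives $\Phi\ge\frac23\varphi$, and thus $g_2\le\varphi^2/9$. Since $Q\le3$, the maximum principle gives

$$r_2\le\tfrac19(3-\partial_x^2)^{-1}\varphi^2.$$

The right side is positive and has integral $32/405$. The factor multiplying $r_2$ in $B$ lies in $[0,1+\frac54\pi^2]$. It follows that

$$B(\mu_*)\le\mu_*\Big(16-\frac{9\pi^2}8\Big)-\frac{5\pi^2}{24}+\frac{16}{405}\Big(1+\frac{5\pi^2}4\Big)<1.19-2.05+0.53<0.$$

Put $\alpha_*=-B(\mu_*)/\int\varphi^2>0$. Let $(\mu,\alpha)$ range over a small fixed closed disc about $(\mu_*,\alpha_*)$. For a given $k<k_0$, put $A=((\frac54-k^2)/\alpha)^{1/2}$.

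Then (2.10) is an invertible affine system, solved by the centre of the disc, plus a continuous error that tends uniformly to zero as $k\uparrow k_0$. Brouwer's theorem gives a solution for every $k$ close enough to $k_0$. This solves (2.6).

### 2.4. Removing the truncation

The norm of $Y$ gives no useful bound in the wake $x\to-\infty$. There we use an energy identity, with $x$ as the evolution variable.

Let $\rho=e^{-|x|/2}$. The operators $\Lambda^{-1}$ and $\nabla\Lambda^{-1}$ preserve pointwise bounds by $\rho$ and by $\omega$. Since $\omega(z)\le e^{\lambda|x-z|/2}\omega(x)$, we also have

$$J_\lambda\rho+\lambda J_\lambda\omega\le C\omega.\tag{2.11}$$

From $\|q\|_Y\le CA$ we get $|Qq|\le CA\rho$. Then (2.4)–(2.6) and (2.11) give

$$|f|+|\nabla f|+|q|\le C(A\rho+A^{3/2}\omega)\le CA\omega.\tag{2.12}$$

Using $|N(x,q)|\le Cq^2$ and $\lambda\simeq A^2$, we deduce

$$|Qq+N(x,q)|\le CA(\rho+\lambda\omega).\tag{2.13}$$

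For a difference quotient $\partial_y^h$, equation (2.6) gives $\|\partial_y^hf\|_{Y^1}\le C+CA^{3/4}\|\partial_y^hf\|_{Y^1}$. Thus $|Dv|\le Ce^{-x/2}$, the right side of (2.6) is locally Lipschitz, and $f\in C^2$.

Define

$$E(x)=\int\Big(\tfrac12\big(v^2+(Dv)^2+(Df)^2\big)-f_xDv\Big)dy.$$

Since $v_x=\lambda v-Df$, integration by parts in $y$ gives

$$E'=\lambda\int\big(v^2+(Dv)^2-f_xDv\big)dy+\int(\Lambda f)\,Dv\,dy.$$

The largest nonlinear term cancels exactly, because $\int N(x,v)Dv\,dy=0$.

Let $\widetilde E=E+C_0A^2\omega^2$. For large fixed $C_0$, (2.12) gives $\widetilde E\simeq\|v(x,\cdot)\|_{H^1}^2+A^2\omega^2$. By (2.12), (2.13) and $|\omega'|\le\lambda\omega$,

$$\big|(\lambda-\partial_x)\widetilde E^{1/2}\big|\le CA(\rho+\lambda\omega).$$

Since $\widetilde E\to0$ at $+\infty$, (2.11) yields $\widetilde E^{1/2}\le CA\omega$. Hence

$$|q|+|v|\le CA\omega\le A^{3/4}\omega,$$

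and the truncation is inactive everywhere.

Thus $\Psi$ solves the equation in (2.1), $|\nabla\Psi|\le C\omega$, and $\Psi_x=-Q+O(A)\not\equiv0$. Finally, $\nabla\Psi=\frac12J_\lambda\nabla\Lambda^{-1}|\nabla\Psi|^2$, and $J_\lambda$ is bounded on every $H^m$. Since $H^m\cap L^\infty$ is an algebra, induction gives $\nabla\Psi\in H^\infty$. ∎

## 3. A linear lemma

We will not need the profile to be stable. For a real Hilbert space $X$, let $C_\sigma$ be the space of continuous maps $w:[0,\infty)\to X$ with finite norm $\|w\|_\sigma=\sup_s e^{\sigma s}\|w(s)\|$.

**Lemma 4.** *Let $\mathcal A=\mathcal A_0+\mathcal K$, where $\mathcal K$ is compact and $\mathcal A_0$ generates a $C_0$-semigroup with $\|e^{s\mathcal A_0}\|\le Ce^{-s}$. For every $\sigma\in(0,1)$ outside a countable set, there are $\gamma>0$ and a finite-rank spectral projection $P$ such that*

$$\|e^{s\mathcal A}(I-P)\|\le Ce^{-(\sigma+\gamma)s},\qquad\|e^{-s\mathcal A}P\|\le Ce^{(\sigma-\gamma)s}\qquad(s\ge0).\tag{3.1}$$

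*Let $\mathcal F$ be a subspace that $P$ maps isomorphically onto $PX$. For $w_0\in X$ and $F\in C_\sigma$, the problem*

$$w_s=\mathcal Aw+F,\qquad w(0)\in w_0+\mathcal F,$$

*has a unique mild solution $w=\mathcal S(w_0,F)$ in $C_\sigma$. The linear operator $\mathcal S$ is bounded and depends continuously on $\mathcal F$.*

*Proof.* A compact perturbation does not change the essential growth bound of a semigroup. To the right of any vertical line beyond that bound, the generator has only finitely many spectral points, all eigenvalues of finite multiplicity, and the semigroup splits accordingly [8, IV.2.12 and V.3.1]. This gives (3.1) whenever no eigenvalue has real part $-\sigma$.

Membership in $C_\sigma$ forces

$$Pw(s)=-\int_s^\infty e^{(s-s')\mathcal A}PF(s')\,ds'.$$

Then $w(0)=w_0+(P|_{\mathcal F})^{-1}(Pw(0)-Pw_0)$, and Duhamel's formula determines $(I-P)w$. These formulas and (3.1) prove the remaining claims. ∎

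In each application $C_c^\infty$ is dense in $X$, so we choose $\mathcal F\subset C_c^\infty$. For our vector fields density holds because a curl-free field orthogonal to all gradients is harmonic, hence zero.

## 4. Proof of Theorem 1 in case (I)

Write $\mathbf U=(\eta,u)$ and $D_b=\Lambda_b^{-1}\operatorname{div}$. System (1.1) is $\mathbf U_t=\mathcal M\mathbf U+\mathcal B(\mathbf U)$, where

$$\mathcal M\mathbf U=-\big(D_b(1+a\Delta)u,\ \nabla\Lambda^{-1}(1+c\Delta)\eta\big),\qquad \mathcal B(\mathbf U)=-\big(D_b(\eta u),\ \tfrac12\nabla\Lambda^{-1}|u|^2\big).$$

The group $e^{t\mathcal M}$ is unitary for the norm

$$\|\mathbf U\|_X^2=\int\langle\xi\rangle^6\Big(\frac{(1-c|\xi|^2)(1+b|\xi|^2)}{(1-a|\xi|^2)(1+|\xi|^2)}|\hat\eta|^2+|\hat u|^2\Big)d\xi,$$

where equal factors are cancelled if $a=c$. Thus $X=H^j\times H^3$ for some $j\in\{2,3,4\}$, and $\mathcal B$ is a bounded quadratic map on $X$. By the usual tame product estimates, an $X$-solution with $H^\infty$ data stays in $H^\infty$ as long as it exists. The same holds for perturbations of a background.

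Let $\mathbf W=(0,W)$. The derivative of $\mathcal B$ at $\mathbf W$ is

$$\mathcal K(\zeta,w)=-\big(D_b(\zeta W),\ \nabla\Lambda^{-1}(W\cdot w)\big).$$

It is diagonal. It is also compact, because it gains a derivative and $W$ decays with all its derivatives.

Apply Lemma 4, with a common $\sigma$, to both blocks of

$$\mathcal A=\kappa\partial_x-1+\mathcal K=\operatorname{diag}(\mathcal A_1,\mathcal A_2).$$

This gives $\mathcal F=\mathcal F_1\times\mathcal F_2\subset C_c^\infty$. Let $K\subset\Omega$ be a compact set containing the supports of all elements of $\mathcal F_1$.

### 4.1. Positive data for the limit system

Unstable modes impose finitely many conditions on the initial depth. The next proposition shows that these conditions can be met by nonnegative data, after adding a long, weak current far behind the wave.

**Proposition 5.** *The system $\mathbf w_s=\mathcal A\mathbf w+\mathcal B(\mathbf w)$ has solutions $\mathbf w^0=(\zeta,w)$ of arbitrarily small $C_\sigma$ norm such that $\mathbf w^0(0)\in C_c^\infty$, $\zeta(0)\ge0$, and $\zeta(0)>0$ on $K$.*

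*Proof.* We take $T=1$ in this proof. Constants are independent of the small parameter $\delta$.

**Step 1: the velocity.** Fix $\chi\in C_c^\infty((-2,-1))$ with range $[0,1]$, and put

$$v_\delta=\big(2b\delta\chi'(\delta x),0\big),\qquad\|v_\delta\|_{H^3}\le C\sqrt\delta.$$

The equation for $w$ does not involve $\zeta$. Lemma 4 and the contraction principle give a solution with $w(0)\in v_\delta+\mathcal F_2$ and $\|w\|_\sigma\le C\sqrt\delta$. Then $u=\tau^{-1}\Theta_s(W+w)$ solves (1.2).

Write $[f]=\int\sup_y|f|\,dx$. The operator $\nabla\Lambda^{-1}$ is bounded in this norm, and $[fg]\le C\|f\|_{H^1}\|g\|_{H^1}$. Subtracting the equations for $u$ and $u_*$ gives $[(u-u_*)_t]\le C\sqrt\delta\,\tau^{-2}$. Hence

$$[u-u_*-v_\delta]\le\frac{C\sqrt\delta}\tau,\qquad[v_\delta]\le C,\qquad\int_{-\infty}^{-Z}\sup_y|u_*|\,dx\le\frac{Ce^{-\lambda Z/2}}\tau\quad(Z\ge0).\tag{4.1}$$

Also $[u]\le C/\tau$.

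**Step 2: duality.** By a Neumann series, the solvability statement of Lemma 4 holds, uniformly in small $\delta$, for

$$\zeta_s=\mathcal A_1\zeta-D_b(\zeta w)+F.\tag{4.2}$$

Given $\zeta_0$, let $\zeta\in C_\sigma$ be the solution with $F=0$ and $\zeta(0)\in\zeta_0+\mathcal F_1$. Put $P_\delta\zeta_0=\zeta_0-\zeta(0)$. This defines uniformly bounded projections onto $\mathcal F_1$. The kernel of $P_\delta$ consists of the data whose homogeneous solution lies in $C_\sigma$.

We claim that, for all small $\delta$,

$$P_\delta\{\zeta_0\in C_c^\infty:\zeta_0\ge0\}=\mathcal F_1.\tag{4.3}$$

This proves the proposition. Indeed, take a nonnegative test function that is positive on $K$. By (4.3) we can add another nonnegative test function so that the sum lies in $\ker P_\delta$. Then multiply the sum by a small constant.

Suppose that (4.3) fails along a sequence $\delta\to0$. A proper convex cone in a finite-dimensional space lies in a closed half-space. So there is a nonnegative distribution $\ell\in H^{-j}$, of norm one, with $\ell=\ell\circ P_\delta$.

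If $\zeta$ solves (4.2) with $F=0$, then $h=\tau^{-1}\Theta_s\zeta$ solves $h_t=-D_b(hu)$, a linear ODE in $H^j$. Let $m$ solve the adjoint ODE

$$m_t=-u\cdot\nabla g,\qquad g=\Lambda_b^{-1}m,\qquad m(0)=\ell.$$

Then $\langle m(t),h(t)\rangle=\ell(\zeta(0))$.

Cut $\zeta$ off smoothly in time on $[s_1,s_1+1]$. The result solves (4.2) with a force satisfying $\|F\|_\sigma\le Ce^{\sigma s_1}\|\zeta(s_1)\|$. There is another solution in $C_\sigma$ with this force and with data of norm at most $C\|F\|_\sigma$. The two data differ by an element of $\ker P_\delta$. Therefore $|\ell(\zeta(0))|\le Ce^{\sigma s_1}\|\zeta(s_1)\|$, which says that

$$\|m(t)\|_{H^{-j}}\le C\tau^{1-\sigma}.$$

In particular,

$$m(t)=\int_t^1u\cdot\nabla g\,dt'.\tag{4.4}$$

Multiplication by $u$ has norm at most $C/\tau$ on $H^r$ for $|r|\le3$. Each use of (4.4) thus gains a derivative, and after $j$ steps we have

$$\|m(t)\|_{L^2}\le C\tau^{1-\sigma}.\tag{4.5}$$

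The restriction of $\ell$ to $\mathcal F_1$ has norm bounded below, since the $P_\delta$ are uniformly bounded. As $m(0)\ge0$, this gives

$$\int_Km(0)\ge c_0>0.\tag{4.6}$$

**Step 3: a weighted bound.** Let $\nu=b^{-1/2}$. On a transverse Fourier mode of frequency $\xi$, the kernel of $\Lambda_b^{-1}$ is $e^{-\nu_\xi|x|}/(2b\nu_\xi)$, where $\nu_\xi^2=\nu^2+\xi^2$. Hence

$$\|\nabla g(t,x)\|_{L^2_y}\le C\int e^{-\nu|x-z|}\|m(t,z)\|_{L^2_y}\,dz.\tag{4.7}$$

Let $\rho_n=\min(e^{-\nu x},e^{\nu(x+2n)})$ and $M_n(t)=\int\rho_n\|m\|_{L^2_y}dx$. By (4.5), $\tau^{\sigma-1}M_n$ is bounded for each $n$. By (4.7),

$$\rho_n(x)\|\nabla g(t,x)\|_{L^2_y}\le CM_n(t),\qquad\|\nabla g(t,x)\|_{L^2_y}\le C\tau^{1-\sigma}.$$

In (4.4), use the first bound for $x<-Z$ and the second for $x\ge-Z$. For large fixed $Z$ and small $\delta$, (4.1) gives

$$M_n(t)\le C\tau^{1-\sigma}+\int_t^1\Big(\frac{1-\sigma}{2(1-t')}+C\Big)M_n(t')\,dt'.$$

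The function $\overline M(t)=\sup_{t'\ge t}(1-t')^{\sigma-1}M_n(t')$ therefore satisfies $\overline M\le C+\frac12\overline M+C\int_t^1\overline M$. Gronwall's lemma bounds it uniformly in $n$. Letting $n\to\infty$, we get

$$\int e^{-\nu x}\|m\|_{L^2_y}dx+\sup_xe^{-\nu x}\|\nabla g\|_{L^2_y}\le C\tau^{1-\sigma}.\tag{4.8}$$

**Step 4: the contradiction.** Denote integration in $y$ by a bar. Set

$$\Gamma(t,x)=\int_x^\infty e^{-\nu z}\bar m(t,z)\,dz,\qquad(\mathcal If)(t)=\int_t^1f(t')\,dt'.$$

By (4.8), $|\Gamma|\le C$ and $|\Gamma_t|\le C\tau^{-\sigma}$. Along a subsequence, $\Gamma(\cdot,-1/\delta)$ converges in $C[0,1]$ to some $\Gamma_*$. By (4.6), $\Gamma_*(0)>0$.

Differentiating $\bar g=\frac\nu2e^{-\nu|\cdot|}*\bar m$ gives

$$2b\,e^{-\nu x}\bar g_x=\Gamma-\int_{-\infty}^xe^{-2\nu(x-z)}e^{-\nu z}\bar m(t,z)\,dz.$$

The last term has $L^1_x$ norm at most $C\tau^{1-\sigma}$. Insert $u=v_\delta+(u-v_\delta)$ in (4.4), and use (4.1) and (4.8). We obtain

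$$-\Gamma_x=\delta\chi'(\delta x)\,\mathcal I\Gamma+R,\qquad\int_{-2/\delta}^{-1/\delta}\sup_t|R|\,dx\le C\sqrt\delta\int_0^1\tau^{-\sigma}dt\le C\sqrt\delta.$$

This is an ODE in $x$ with values in $C[0,1]$, where $\mathcal I$ is bounded. Integrating it gives

$$\Gamma(\cdot,x)=e^{-\chi(\delta x)\mathcal I}\,\Gamma_*+o(1)\qquad\text{uniformly for }-2/\delta\le x\le-1/\delta.$$

Since $m(0)\ge0$, the function $\Gamma(0,\cdot)$ is monotone. Its values at both endpoints tend to $\Gamma_*(0)$. As $\chi$ takes every value in $[0,1]$, it follows that

$$(e^{-r\mathcal I}\Gamma_*)(0)=\Gamma_*(0)\qquad(0\le r\le1).$$

Expanding in $r$ gives $\int_0^1t^n\Gamma_*(t)\,dt=0$ for all $n\ge0$. Hence $\Gamma_*=0$, which contradicts $\Gamma_*(0)>0$. ∎

### 4.2. Return to the full system

Let $\mathbf U_B$ be the background and $\mathbf U_B^s=\Theta_{-s}\mathbf U_B$. Put

$$\mathbf U(t)=\mathbf U_B+\tau^{-1}e^{-\tau\mathcal M}\Theta_s(\mathbf W+\mathbf w(s)).\tag{4.9}$$

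By (2.2), system (1.1) becomes $\mathbf w_s=\mathcal A\mathbf w+\mathcal N_T(\mathbf w)$, where

$$\mathcal N_T(\mathbf w)=e^{\tau\mathcal M}\Big(\mathcal B\big(e^{-\tau\mathcal M}(\mathbf W+\mathbf w)+\tau\mathbf U_B^s\big)+\tau^2\mathcal M\mathbf U_B^s\Big)-\mathcal B(\mathbf W)-\mathcal K\mathbf w.$$

This is a quadratic polynomial in $\mathbf w$, with the following properties.

* The constant term is $O(\tau)$, because $\mathbf W$, $\mathcal B(\mathbf U_B)$ and $\mathcal M\mathbf U_B$ lie in $H^\infty$.
* The linear term is $e^{\tau\mathcal M}\mathcal Ke^{-\tau\mathcal M}-\mathcal K+O(\tau)$. Its operator norm tends to zero with $\tau$, because $\mathcal K$ is compact and the group is unitary and strongly continuous.
* The quadratic term is $e^{\tau\mathcal M}\mathcal B(e^{-\tau\mathcal M}\mathbf w)$. It is bounded by $C\|\mathbf w\|^2$ and converges to $\mathcal B(\mathbf w)$ uniformly on compact sets.

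Let $\mathcal S_T$ be the operator of Lemma 4 for the subspace $e^{T\mathcal M}\mathcal F$. Then $\mathcal S_T\to\mathcal S$ as $T\to0$. Take $\mathbf w^0$ from Proposition 5 with $\|\mathbf w^0\|_\sigma\le r$, and consider

$$\mathbf w\longmapsto\mathcal S_T\Big(e^{T\mathcal M}(\mathbf W+\mathbf w^0(0))-\mathbf W,\ \mathcal N_T(\mathbf w)\Big).$$

For small fixed $r$ and all small $T$, this map has Lipschitz constant at most $\frac12$ on the ball of radius $2r$ in $C_\sigma$. The three properties give $\mathcal N_T(\mathbf w^0)\to\mathcal B(\mathbf w^0)$ in $C_\sigma$; for large $s$ we use that the quadratic terms are $O(e^{-2\sigma s})$. So the image of $\mathbf w^0$ tends to $\mathbf w^0$. The map therefore has a fixed point, which tends to $\mathbf w^0$ as $T\to0$.

The corresponding initial value is

$$\mathbf U(0)=\mathbf U_B+T^{-1}\big(\mathbf W+\mathbf w^0(0)+\mathbf f_T\big),\qquad\mathbf f_T\in\mathcal F,\quad\mathbf f_T\to0.$$

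It is an $H^\infty$ perturbation of the background. The first component of $\mathbf f_T$ is supported in $K$, where $\zeta(0)$ has a positive minimum. Hence $\eta(0)\ge\eta_B$ for small $T$. The convergence in Theorem 1 follows from (4.9) and $\mathbf w\in C_\sigma$. ∎

## 5. Proof of Theorem 1 in case (II)

Put $h=1+\eta$, $h_B=1+\eta_B$ and $\tilde\eta=\eta-\eta_B$. The system is

$$h_t+\operatorname{div}(hu)=0,\qquad u_t=-\nabla\Lambda^{-1}\big(h+\tfrac12|u|^2\big).$$

This is a transport equation coupled to an ODE. The standard energy method (compare [7, Theorem 2.1]) gives a unique maximal smooth solution, depending continuously on the data. For $m\ge3$, Moser's inequalities give

$$E_m'\le C_m\big(1+\|h\|_{L^\infty}+\|u\|_{W^{1,\infty}}\big)E_m,\qquad E_m=1+\|\tilde\eta\|_{H^m}^2+\|u-u_B\|_{H^{m+1}}^2.\tag{5.1}$$

The depth stays positive along characteristics.

### 5.1. Entropy and continuation

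Let $\mathcal E=\int\big(h\log(h/h_B)-h+h_B\big)\ge0$. Integration by parts gives

$$\mathcal E_t=-\int\tilde\eta\,(\operatorname{div}u+u\cdot\nabla\log h_B).\tag{5.2}$$

Young's inequality for the entropy reads

$$\int\tilde\eta f\le\mathcal E+\int h_B(e^f-1-f).\tag{5.3}$$

In two dimensions the last integral is bounded on bounded subsets of $H^1$, by Trudinger's inequality. Applying (5.3) to $f/\theta$ gives

$$\|\tilde\eta\|_{H^{-1}}\le\theta\mathcal E+C_\theta\qquad\text{for every }\theta>0.\tag{5.4}$$

**Lemma 6.** *If $\mathcal E+\|u-u_B\|_{H^1}$ is bounded on a finite interval $[0,t_1)$, then the smooth solution continues past $t_1$.*

*Proof.* Let $G$ be the kernel of $\Lambda^{-1}$, and let $R=h+\frac12|u|^2\ge0$. The kernel decays exponentially and has a logarithmic singularity with coefficient $1/(2\pi)$. So $\int(e^G-1-G)<\infty$. Inequality (5.3) and the embedding $H^1\subset L^4$ show that $G*R$ is bounded. Consequently

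$$\partial_t\operatorname{div}u=R-G*R\ge-C.\tag{5.5}$$

Thus $\operatorname{div}u$ is bounded below, and the transport equation bounds $h$.

Now $R$ is bounded in $L^\infty+L^3$, and $\nabla G\in L^1\cap L^{3/2}$. Hence $u_t$ and $u$ are bounded. By the identity in (5.5), so is $\operatorname{div}u$.

Since $u$ is curl-free, the logarithmic inequality of [3] gives $\|\nabla u\|_{L^\infty}\le C(1+\log E_3)$. Then (5.1) bounds every $E_m$. ∎

### 5.2. Shooting

Apply Lemma 4 to $\mathcal A_2=\kappa\partial_x-1-\nabla\Lambda^{-1}(W\cdot\;)$ on $X=L^2$. Write $u=u_B+\tau^{-1}\Theta_s(W+w)$. As long as $\|w\|_{H^1}\le1$,

$$w_s=\mathcal A_2w+\mathcal N,\qquad\mathcal N=-\nabla\Lambda^{-1}\big(\tfrac12|w|^2+\tau^2\Theta_{-s}\tilde\eta\big)+O_{H^1}(\tau).$$

The last term collects the contributions of the background.

Let $Z=\frac12\|w\|_{H^1}^2+\tau^2\mathcal E$. By (5.4),

$$\|\mathcal N\|_{L^2}\le C(Z+\tau).\tag{5.6}$$

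Differentiate $Z$ and use (5.2). The two terms containing $\tau^2(\Theta_{-s}\tilde\eta)\operatorname{div}w$ cancel, leaving

$$Z_s+2Z\le\int\big(W\cdot w+\tfrac12|w|^2\big)\operatorname{div}w+C\tau\|w\|_{H^1}+C\tau^2\|\tilde\eta\|_{H^{-1}}.$$

The integral is at most $CZ^{1/2}(\|w\|_{L^2}+Z)$. Using (5.4) with small $\theta$, we obtain

$$Z_s+(1+\sigma)Z\le C\big(\|w\|_{L^2}^2+\tau^2\big)\tag{5.7}$$

whenever $Z$ is below a fixed small constant.

Choose a Euclidean norm on $PX$ such that $\langle(\mathcal A_2+\sigma)p,p\rangle\ge\gamma_0|p|^2$, with $\gamma_0>0$. Let $r=\sqrt T$. For $p\in PX$ with $|p|\le r$, take the data

$$\tilde\eta(0)=0,\qquad w(0)=(P|_{\mathcal F})^{-1}p.$$

We claim that, for small $T$, as long as $e^{\sigma s}|Pw|\le r$, the solution remains smooth and

$$Z(s)\le Cr^2e^{-2\sigma s}.\tag{5.8}$$

Assume the weaker bound $Z\le r^{3/2}e^{-2\sigma s}$, which holds strictly at $s=0$. Then (5.6) gives $\|\mathcal N\|_{L^2}\le Cr^{3/2}e^{-\sigma s}$. By (3.1), $\|w\|_{L^2}\le Cre^{-\sigma s}$. Since $1+\sigma>2\sigma$, inequality (5.7) gives (5.8). A continuity argument and Lemma 6 prove the claim.

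At a time when $e^{\sigma s}|Pw|$ reaches $r$,

$$\frac12\frac d{ds}|e^{\sigma s}Pw|^2\ge\gamma_0r^2-Cr^{5/2}>0.$$

Exits are therefore transverse, and data with $|p|=r$ exit at once. If every $p$ led to an exit, the value of $e^{\sigma s}Pw$ at the exit time would define a continuous retraction of the ball onto its boundary. This is impossible. (If $P=0$, there is no exit to consider.)

Hence (5.8) holds for all $s\ge0$ for some $p$. The solution is smooth on $[0,T)$, and $w\to0$ in $H^1$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

In one dimension the depth takes part in the profile. We seek $U,H\in H^\infty(\mathbb R)$ with

$$\Lambda(\lambda-\partial_x)U+\big(H+\tfrac12U^2\big)'=0,\qquad\Lambda_b(2\lambda-\partial_x)H+(HU)'=0.\tag{6.1}$$

We keep $Q,S,\mathcal L,J_\lambda,\rho,\omega$ from Section 2. Now $\lambda>0$ is the small parameter.

**Construction of the profile.** The unknowns are functions $f,g\perp Q'$ and numbers $\alpha,\beta$. Set

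$$F=Q+\lambda f,\qquad q=f-J_\lambda F,\qquad U=Q+\lambda q,$$

$$G=Q'+\lambda g,\qquad p=g-2J_{2\lambda}G,\qquad V=Q'+\lambda p,$$

and let $H=\lambda\alpha V$ and $1-1/b=\lambda\beta$.

Then $(\lambda-\partial_x)U=-F'$ and $(2\lambda-\partial_x)V=-G'$. It therefore suffices to solve $\Lambda F=H+\frac12U^2$ and $\Lambda_bG=VU$. These equations are

$$\mathcal Lf=\alpha V+Q(q-f)+\tfrac\lambda2q^2,\qquad\mathcal Lg=Q(p-g)+qV+\beta(G-VU).$$

Let $\rho_\lambda=\rho+\sqrt\lambda\,\omega$, and use the norm $\sup|\cdot|/\rho_\lambda$ for $f$ and $g$. On bounded sets, (2.11) and $J_{2\lambda}Q'=-Q+2\lambda J_{2\lambda}Q$ give

$$q=O(\omega),\qquad p=g+2Q+O(\sqrt\lambda\,\omega),\qquad Q\,(q-f+S)=O(\sqrt\lambda\,\rho).$$

Since $Q'-QQ'=Q'''$, the equations become

$$\mathcal Lf-\alpha Q'=-QS+R_1,\qquad\mathcal Lg-\beta Q'''-fQ'=2Q^2-SQ'+R_2.\tag{6.2}$$

On bounded sets, the $R_i$ and their Lipschitz constants are $O(\sqrt\lambda)$ in our norm.

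By the Fredholm argument of Section 2.1, $\mathcal L$ is invertible on bounded continuous functions orthogonal to $Q'$. The identity $f=\Lambda^{-1}(Qf+\mathcal Lf)$ shows that the inverse is uniformly bounded in our norm. Since $\int Q'^2$ and $\int Q'Q'''$ are nonzero, the triangular left side of (6.2) has a uniformly bounded inverse.

The contraction principle now gives a unique solution in a large fixed ball, for all small $\lambda$. Testing the first equation against $Q'$ gives $\alpha\to6$. As in Section 2.4, $U$ and $V$ lie in $H^\infty$. Both $U$ and $H$ are nonzero.

The function $b(\lambda)$ tends to $1$ as $\lambda\to0$. It is also continuous. Indeed, if $\lambda_n\to\lambda>0$, a subsequence of the solutions converges locally uniformly to a solution in the same ball, and that solution is unique.

**The sign of $b-1$.** Multiply the first equation of (6.1) by $V$. Multiply the second, written for $V$, by $U$. Adding and integrating gives

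$$3\lambda\int V\Lambda U=(b-1)\int U''(2\lambda-\partial_x)V.\tag{6.3}$$

By the equations, $f$, $g$ and their first two derivatives are $O(\rho_\lambda)$. Also $q'=f'+U$ and $p'=g'+2V$. Thus $q,q''=O(\omega)$ and $p,p'=O(\rho_\lambda)$. The integral on the right of (6.3) therefore tends to $-\int Q''^2$, while

$$\int V\Lambda U=\lambda\int\big(\tfrac12pQ^2+qQQ'\big)+O(\lambda^{3/2}).$$

Test the equation for $g$ against $Q$, and use $\mathcal LQ=-Q^2/2$. This gives

$$\int\big(\tfrac12gQ^2+qQQ'\big)=-2\int Q^3+o(1).$$

Since $p=g+2Q+O(\sqrt\lambda)$, we find $\int V\Lambda U=-\lambda\int Q^3+o(\lambda)$. Hence

$$b(\lambda)-1=\Big(\frac{3\int Q^3}{\int Q''^2}+o(1)\Big)\lambda^2>0.$$

By the intermediate value theorem, a profile exists for every $b$ in some interval $(1,1+\delta_0)$.

**The solution.** Fix such a $b$, let $\kappa=1/\lambda$, and write

$$\eta=\eta_B+\tau^{-2}\Theta_s(\kappa^2H+\zeta),\qquad u=u_B+\tau^{-1}\Theta_s(\kappa U+w).$$

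On $X=H^1\times H^1$, the equation for $\mathbf w=(\zeta,w)$ is $\mathbf w_s=(\mathcal A_0+\mathcal K)\mathbf w+\mathcal N_T(\mathbf w)$, where

$$\mathcal A_0\mathbf w=\big(\kappa\zeta_x-2\zeta,\ \kappa w_x-w-\Lambda^{-1}\zeta_x\big),$$

$$\mathcal K\mathbf w=-\partial_x\big(\Lambda_b^{-1}(\kappa U\zeta+\kappa^2Hw),\ \Lambda^{-1}(\kappa Uw)\big).$$

The operator $\mathcal A_0$ is triangular, so $\|e^{s\mathcal A_0}\|\le Ce^{-s}$. The operator $\mathcal K$ is compact. The remainder $\mathcal N_T$ is a bounded quadratic map plus an affine map of size $O(\tau)$.

By Lemma 4, for small $T$ the map $\mathbf w\mapsto\mathcal S(0,\mathcal N_T(\mathbf w))$ is a contraction of a small ball in $C_\sigma$. Its fixed point has norm $O(T)$ and initial value in $\mathcal F\subset C_c^\infty$. The resulting solution of (1.1) is smooth on $[0,T)$ and has the stated blow-up rates. ∎
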